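\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{corol}[defi]{Corollary}
\newtheorem{examp}[defi]{Example}

\newcommand{\ol}{\overline}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\sse}{\subseteq}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\pao}[2]{\langle #1\to #2\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\rk}{r}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\csp}{csp}
\DeclareMathOperator{\vsp}{vsp}
\DeclareMathOperator{\msp}{msp}
\DeclareMathOperator{\Peb}{Peb}
\DeclareMathOperator{\peb}{peb}

\begin{document}

\title{Bounding and separating monomial, variable and clause space via nested input resolution}
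\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{hardness} of an unsatisfiable clause-set is the nesting depth of input resolution needed to refute it. It underlies the hierarchy $\mc{SLUR}_k=\mc{UC}_k$ of Gwynne and Kullmann, and it bounds the space of refutations from above. We ask when it also bounds space from below, with no restriction on the length of refutations.

If each of the $n$ variables of a clause-set is replaced by an exclusive-or of two variables, then a refutation of the result in space $s$ implies hardness $O(s^3\log^2 n)$. This holds even if the memory may contain an arbitrary function of $s$ clauses. Consequently there are XOR-pebbling formulas, with resolution refutations of linear length and width $6$, which need monomial space $\Omega(n^{1/3}/\log n)$ in polynomial calculus over every field. It also follows that variable space and resolution depth are polynomially equivalent up to logarithmic factors, which answers a question of Razborov.

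Without the substitution no such bound holds. There are 4-CNFs with $2^{O(h^2)}$ variables, clause space $O(h)$ and hardness $2^{\Omega(h)}$. This separates clause space from the logarithm of tree-resolution size, answering a question of Papamakarios and Razborov. The same construction gives 4-CNFs of constant clause space all of whose constant-space refutations have superpolynomial length.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The space of a refutation is the memory needed to go through it step by step \cite{ET01,ABRW02}; see \cite{Nor13,BuN21} for surveys. For tree-resolution this quantity is well understood. Up to an additive constant it is the \emph{hardness} $\hd(F)$, the least $k$ such that $k$-times nested input resolution refutes the clause-set $F$ \cite{Ku99,Ku04,ABLM08}. Gwynne and Kullmann \cite{GK12} based their hierarchy $\mc{UC}_k$ on this measure, and showed that it also governs the process of assigning arbitrary literals under a look-ahead of level $k$. Their subject was the representation of boolean functions. We apply these ideas to two groups of problems in proof complexity:
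\begin{description}
\item[Monomial space] Can a clause-set with narrow resolution refutations require large space in polynomial calculus?
\item[Space and length] Can extremely long refutations save a substantial amount of space?
\end{description}
Subsections \ref{sec:intromon} and \ref{sec:introlen} describe the problems and our answers, and Subsection \ref{sec:intromethod} describes the methods.

\subsection{The search for lower bounds on monomial space}
\label{sec:intromon}

In resolution, large width implies large clause space \cite{AD08}. The converse fails: Ben-Sasson and Nordstr\"om \cite{BN08} proved that XOR-pebbling formulas of size $O(n)$, which have refutations of constant width, can require clause space $\Omega(n/\log n)$.

For polynomial calculus with resolution (PCR) one counts the monomials in memory. The lower-bound method of \cite{ABRW02} was developed into a general framework in \cite{BG15}. In \cite{FLMNV13} it was shown that resolution width $w$ implies monomial space $\Omega(w)$ after XOR-substitution. This separates space from size in PCR, but the formulas have large width, and their short proofs depend on the characteristic of the field. Galesi, Ko{\l}odziejczyk and Thapen \cite{GKT19} obtained the bound $\Omega(\sqrt w)$ without substitution.

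These bounds give nothing when $w$ is constant. Whether the pebbling lower bounds carry over to PCR is a long-standing question \cite{Nor13,FLMNV13}. What was known are trade-offs, which bound the product of the space and the logarithm of the length \cite{HN12,BNT13,PR22}. They leave open that exponentially long refutations of constant space exist.

We prove the lower bound $\Omega(n^{1/3}/\log n)$ for refutations of any length over any field (Theorem \ref{thm:pcr}).

\subsection{Space without a bound on length}
\label{sec:introlen}

Razborov \cite{Ra18} showed that total space and resolution depth are equivalent up to a polynomial and factors $\log n$. For \emph{variable space}, the number of distinct variables in memory, he obtained the equivalence only after penalising very long refutations, and he left open whether the penalty is needed. We show that it is not (Theorem \ref{thm:vsp}).

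Papamakarios and Razborov \cite{PR22} found a parallel situation for \emph{clause space}. Multiplied by the logarithm of the length, it is equivalent in the same sense to the logarithm of tree-resolution size, and thus to hardness. They left open whether clause space itself, or monomial space, is equivalent to these measures. The known gaps between clause space and hardness were logarithmic factors \cite{JMNZ12,TW21}. Here the answer is negative (Corollary \ref{cor:sep}).

Finally, for bounded clause length, constant clause space implies constant width and hence polynomial length \cite{AD08}. It is an old question whether constant space and polynomial length can then be achieved by one refutation; see \cite{Nor13,BuN21}. Superpolynomial trade-offs were known for arbitrarily slowly growing space, but for constant space the known lower bounds on length were polynomial \cite{BN11,PR22}. This answer is negative as well (Corollary \ref{cor:const}).

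\subsection{Connecting hardness and space}
\label{sec:intromethod}

We use both sides of hardness that are brought together in \cite{GK12}.

The first side is that of \emph{decisions}. While hardness is high, look-ahead of a lower level sees no contradiction, and one can go on assigning literals. After XOR-substitution, any literal on an untouched pair of variables can be made true at a cost of two units of hardness. We spend hardness to close in on a step of the refutation where the memory turns from true to false. Bisection would cost the logarithm of the length. Instead we measure an interval of the refutation by the number of small \emph{matchings} between clauses and variables that occur in it. There are only $n^{O(s)}$ of these, however long the interval is, and we can always remove a constant fraction.

Matchings of this kind go back to \cite{ABRW02,BG15}, and an interval between a true and a false configuration is also maintained in \cite{GKT19}. Our step of testing a sample and continuing from its best member resembles the local search of Aldous \cite{Al83}. The new ingredients are the measure and the hitting-set argument which reduces it.

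The second side is \emph{nesting}: a literal may be used as a lemma once its complement has been refuted. We transfer this rule to refutations whose memory is one shallow decision tree, and apply it in the manner of Savitch's recursion \cite{Sa70}. To hold such a tree in few clauses we evaluate it on several copies of the variables, one of which may be wrong. The possibility of a wrong copy keeps the hardness high.

\subsection{Overview}

\textbf{Section \ref{sec:prelim}} fixes notation. \textbf{Section \ref{sec:hard}} collects the tools on hardness, and \textbf{Section \ref{sec:space}} brings the space measures into a common form; both are essentially known material. The first main result is \textbf{Theorem \ref{thm:main}} in \textbf{Section \ref{sec:lower}}, from which we derive \textbf{Theorems \ref{thm:pcr}} and \textbf{\ref{thm:vsp}}. The second is \textbf{Theorem \ref{thm:sep}} in \textbf{Section \ref{sec:upper}}. Remaining questions are discussed in \textbf{Section \ref{sec:conc}}.

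\section{Preliminaries}
\label{sec:prelim}

Our notation is that of \cite{GK12}. A clause is a finite set of literals containing no complementary pair $x,\ol x$, and $\bot$ is the empty clause. A clause-set $F$ is a finite set of clauses, read as their conjunction. Its set of variables is $\var(F)$, and $n(F):=\abs{\var(F)}$. In a $k$-CNF all clauses have at most $k$ literals. The width of a resolution refutation is the length of its longest clause. Logarithms have base $2$ unless stated otherwise.

For a partial assignment $\vp$, we obtain $\vp*F$ by deleting the satisfied clauses and then the false literals. We say that $\vp$ \emph{falsifies} a clause if it makes all its literals false, and \emph{decides} a clause if it satisfies or falsifies it. The smallest assignment falsifying $C$ is $\vp_C$. An assignment is \emph{total on $S$} if its domain is $S$.

The \emph{depth} $\dep(F)$ of an unsatisfiable $F$ is the least height of a resolution refutation. We use its standard description by splitting trees: $\dep(F)=0$ if $\bot\in F$, and otherwise
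\[
\dep(F)=1+\min_{v\in\var(F)}\ \max_{\ve\in\set{0,1}}\dep(\pao v\ve*F).
\]
So for every finite set $S$ of variables there is $\pi$, total on $S$, with
\begin{equation}\label{eq:dep}
\dep(\pi*F)\ge\dep(F)-\abs S .
\end{equation}

\section{Hardness and decisions}
\label{sec:hard}

Subsection \ref{sec:red} recalls hardness and two ways of handling it. In Subsection \ref{sec:xor} we consider XOR-substitution, and in Subsection \ref{sec:peb} the clause-sets from which all our examples are built.

\subsection{The reductions}
\label{sec:red}

\begin{defi}[\cite{Ku99,GK12}]
Let $\rk_0(F):=\set\bot$ if $\bot\in F$, and $\rk_0(F):=F$ otherwise. If some literal $x$ over $\var(F)$ has $\rk_k(\pao x0*F)=\set\bot$, let $\rk_{k+1}(F):=\rk_{k+1}(\pao x1*F)$; if there is none, let $\rk_{k+1}(F):=F$. The \textbf{hardness} $\hd(F)$ of an unsatisfiable $F$ is the least $k$ with $\rk_k(F)=\set\bot$.
\end{defi}

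Thus $\rk_1$ is unit-clause propagation. We need the following facts from \cite{Ku99,Ku04}; see also Sections 4 to 6 of \cite{GK12}.
\begin{description}
\item[(H1)] $\rk_k(F)$ does not depend on the choice of literals. If $\rk_k(F)=\set\bot$, then $\rk_{k'}(\vp*F)=\set\bot$ for all $\vp$ and all $k'\ge k$.
\item[(H2)] $\rk_k(\vp_C*F)=\set\bot$ iff some subclause of $C$ follows from $F$ by $k$-times nested input resolution, that is, by a resolution tree of Horton--Strahler number at most $k$. Such a tree can be evaluated with at most $k+2$ clauses in memory.
\item[(H3)] The least number of leaves of a tree-resolution refutation of $F$ lies between $2^{\hd(F)}$ and $(n(F)+1)^{\hd(F)}$. Moreover $\hd(F)\le n(F)$.
\end{description}

The next two lemmas are forms of arguments from \cite{Ku99} and of the Prover--Delayer game \cite{PI00}. The first says that deciding a clause costs one level, whatever its length.

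\begin{lem}\label{lem:decide}
If $\rk_{k+1}(F)\ne\set\bot$, then for every clause $C$ there is $\vp$ with $\var(\vp)\sse\var(C)$ which decides $C$ and has $\rk_k(\vp*F)\ne\set\bot$. In particular, for unsatisfiable $F$ every clause can be decided while lowering the hardness by at most $1$.
\end{lem}
\begin{proof}
If some $x\in C$ has $\rk_k(\pao x1*F)\ne\set\bot$, take $\vp:=\pao x1$. Otherwise, by (H1), the computation of $\rk_{k+1}(F)$ may begin by making the literals of $C$ false one after another. So $\rk_{k+1}(\vp_C*F)=\rk_{k+1}(F)\ne\set\bot$, and we take $\vp:=\vp_C$.
\end{proof}

The lemma can be iterated. Given the current assignment $\vp$ and an undecided clause $C$, one applies it to $\vp*F$ and the unassigned part of $C$.

\begin{lem}\label{lem:lb}
Let $F$ be unsatisfiable, and let $\mc P_0\supseteq\mc P_1\supseteq\cdots$ be sets of partial assignments, none of which falsifies a clause of $F$. Assume that for all $k\ge0$, all $\vp\in\mc P_{k+1}$ and all literals $x$ over $\var(F)\setminus\var(\vp)$, some $\psi\in\mc P_k$ extends $\vp$ and makes $x$ false. Then $\mc P_k\ne\emptyset$ implies $\hd(F)>k$.
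\end{lem}
\begin{proof}
By (H1) it suffices to show $\rk_k(\vp*F)\ne\set\bot$ for $\vp\in\mc P_k$. This is clear for $k=0$. For $\vp\in\mc P_{k+1}$, induction and (H1) give $\rk_k(\pao x0*(\vp*F))\ne\set\bot$ for all $x$ over $\var(\vp*F)$. Hence $\rk_{k+1}(\vp*F)=\vp*F\ne\set\bot$.
\end{proof}

\subsection{XOR-substitution}
\label{sec:xor}

\begin{defi}
Each $v\in\var(F)$ gets a \textbf{block} $\set{v',v''}$ of two new variables. A \textbf{block assignment} is a partial assignment $\vp$ whose domain is a union of blocks. Its \textbf{parity} assigns $\vp(v')\oplus\vp(v'')$ to $v$ for each of these blocks. The clause-set $F^\oplus$ consists of all $D$ such that $\vp_D$ is a block assignment with parity $\vp_C$ for some $C\in F$.
\end{defi}

\begin{examp}
For $F=\set{\set v,\set{\ol v}}$ the clause-set $F^\oplus$ consists of the four clauses of length two over $v',v''$. We have $\hd(F)=\dep(F)=1$ and $\hd(F^\oplus)=2$.
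\end{examp}

\begin{lem}\label{lem:xor}
Let $F$ be unsatisfiable, and let $\vp$ be a block assignment with parity $\pi$.
\begin{enumerate}
\item\label{xor1} $\vp*F^\oplus=(\pi*F)^\oplus$.
\item\label{xor2} Let $M$ be a set of literals from distinct blocks not assigned by $\vp$. Then $\vp$ has an extension $\psi$ to exactly these blocks which makes all of $M$ true and has $\hd(\psi*F^\oplus)\ge\hd(\vp*F^\oplus)-2\abs M$.
\item\label{xor3} $\dep(F)\le\hd(F^\oplus)\le2\dep(F)$ (compare \cite{Ur11}).
\end{enumerate}
\end{lem}
\begin{proof}
If $\pi$ satisfies $C\in F$, then $\vp$ satisfies all clauses arising from $C$. Otherwise $\vp$ turns them into the clauses arising from the unassigned part of $C$. This is Part \ref{xor1}.

For Part \ref{xor2}, assign the $2\abs M$ variables by applying Lemma \ref{lem:decide} to unit clauses. Then flip both values in each block whose literal in $M$ is false. By Part \ref{xor1} this does not change the resulting clause-set.

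For the first inequality of Part \ref{xor3}, let $\mc P_k$ consist of the block assignments whose parity $\pi$ has $\dep(\pi*F)>k$. A literal in a new block can be made false under either parity, so by \eqref{eq:dep} Lemma \ref{lem:lb} applies. The second inequality follows by induction on $\dep(F)$, applying Part \ref{xor2} to the block of an optimal splitting variable.
\end{proof}

\subsection{Pebbling clause-sets}
\label{sec:peb}

By a \emph{dag} we mean a directed acyclic graph $G$ of indegree at most $2$ with a single sink $z$. Its vertices serve as variables. The Horn clause-set $\Peb(G)$ contains $\set{\ol z}$, and for each vertex $v$ the \emph{vertex clause} $\set v\cup\set{\ol u: u\text{ is a predecessor of }v}$.

In the pebble game, a pebble may be put on a vertex whose predecessors all carry pebbles, and pebbles may be removed at any time. Let $\peb(G)$ be the number of pebbles needed to reach $z$. By \cite{PTC77} there are dags $G_m$, $m\ge2$, with at most $m$ vertices and $\peb(G_m)=\Omega(m/\log m)$.

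\begin{lem}[compare \cite{Ur11}]\label{lem:peb}
$\dep(\Peb(G))\ge\peb(G)-1$. Hence $\dep(\Peb(G_m))=\Omega(m/\log m)$.
\end{lem}
\begin{proof}
We show by induction on $d:=\dep(\pi*\Peb(G))$ that $d+1$ pebbles suffice to reach some vertex of $\set z\cup\pi^{-1}(0)$, if the vertices of $\pi^{-1}(1)$ carry pebbles free of charge. For $d=0$ a falsified clause provides such a vertex. For $d>0$ let $v$ be an optimal splitting variable, and play the strategy for $v\to0$, which uses at most $d$ pebbles. If the vertex it reaches is $v$, keep only the pebble on $v$, and play the strategy for $v\to1$ with $d$ further pebbles. The lemma is the case of empty $\pi$.
\end{proof}

\section{Space measures}
\label{sec:space}

We recall the three measures in Subsection \ref{sec:measures}. In Subsection \ref{sec:chains} we pass to a semantic notion of refutation which covers them all.

\subsection{Resolution and polynomial calculus}
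\label{sec:measures}

A resolution refutation of $F$ of \emph{length} $L$ is presented as a sequence of clause-sets $K_0,\dots,K_L$ with $K_0=\emptyset$ and $\bot\in K_L$. Each step adds a clause of $F$, adds the resolvent of two present clauses, or deletes a clause. The \emph{clause space} is $\max_t\abs{K_t}$, and the \emph{variable space} is $\max_t n(K_t)$. The minima over all refutations are $\csp(F)$ and $\vsp(F)$.

By (H2) we have $\csp(F)\le\hd(F)+2$. Also $\vsp(F)\le\dep(F)$, since a traversal of a splitting tree only keeps clauses over the variables of the current path.

PCR over a field $\mathbb K$ \cite{ABRW02} has an indeterminate $[x]$ for each literal $x$, with value $0$ if $x$ is true and $1$ otherwise. The memory is a set of polynomials, initially empty. A step deletes a polynomial or adds one of the following:
\begin{itemize}
\item the monomial $\prod_{x\in C}[x]$ for some $C\in F$;
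\item an axiom $[x]^2-[x]$ or $[x]+[\ol x]-1$;
\item a linear combination of two present polynomials, or the product of one with an indeterminate.
\end{itemize}
A refutation ends with the polynomial $1$ in memory. Its \emph{monomial space} is the largest number of distinct monomials present at one time, and the minimum is $\msp_{\mathbb K}(F)$. Our lower bounds hold a fortiori if repetitions are counted. By \cite{ABRW02} we have $\msp_{\mathbb K}(F)=O(\csp(F))$.

\subsection{Chains}
\label{sec:chains}

The following is essentially the functional calculus of \cite{ABRW02}.

\begin{defi}
A \textbf{chain} for $F$ of length $L$ is a sequence $f_0,\dots,f_L$ of boolean functions with $f_0=1$ and $f_L=0$, such that for each $t<L$ there is $A\in F$ with $f_t\wedge A\models f_{t+1}$. It has \textbf{space at most $s$} if each $f_t$ is a function of the truth values of the clauses in some clause-set $\Gamma_t$ with $\abs{\Gamma_t}\le s$.
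\end{defi}

Variables outside $\var(F)$ can be fixed to constants without increasing the space.

\begin{lem}\label{lem:tochain}
\begin{enumerate}
\item\label{tc1} A refutation of $F$ of length $L$ and clause space or monomial space $s$ yields a chain for $F$ of length $L$ and space at most $s$.
\item\label{tc2} $F^\oplus$ has a chain of space at most $2\vsp(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
For Part \ref{tc1}, let $f_t$ say that all clauses in memory are true, or that all polynomials in memory vanish. A monomial containing both $[x]$ and $[\ol x]$ always has value $0$, and the value of any other monomial is determined by the truth value of one clause.

For Part \ref{tc2}, take the conjunctions of the $K_t$ and substitute $v'\oplus v''$ for each $v$. Where a clause $C\in F$ is added, conjoin the clauses arising from $C$ one at a time. Every resulting function depends on at most $2\vsp(F)$ variables, that is, on that many unit clauses.
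\end{proof}

\begin{defi}
A \textbf{segment} of a chain is a triple $(\vp,p,q)$ with $0\le p<q\le L$, such that the partial assignment $\vp$ makes $f_p$ constant $1$ and $f_q$ constant $0$.
\end{defi}

\begin{lem}\label{lem:end}
If $(\vp,p,p+1)$ is a segment of a chain for $F$, then $\hd(\vp*F)=0$.
\end{lem}
\begin{proof}
Take $A\in F$ with $f_p\wedge A\models f_{p+1}$. No extension of $\vp$ satisfies $A$, so $\bot\in\vp*F$.
\end{proof}

Bisection now gives the known bound involving the length.

\begin{lem}[compare \cite{PR22}]\label{lem:bisect}
If $F$ has a chain of length $L$ and space at most $s$, then $\hd(F)\le s\lceil\log L\rceil$.
\end{lem}
\begin{proof}
Start with the segment $(\emptyset,0,L)$. For the midpoint $t$, decide the clauses of $\Gamma_t$ by Lemma \ref{lem:decide}, losing at most $s$ in hardness. Then $f_t$ is constant, and one of the two halves is a segment. After at most $\lceil\log L\rceil$ rounds Lemma \ref{lem:end} applies.
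\end{proof}

\section{Hardness bounds space after XOR-substitution}
\label{sec:lower}

We now remove the length from Lemma \ref{lem:bisect} for clause-sets $F^\oplus$. Subsection \ref{sec:match} defines the weight of a segment, Subsection \ref{sec:shrink} shows how to reduce it, and Subsection \ref{sec:cons} draws the consequences.

In the first two subsections we fix an unsatisfiable $F$ with $n:=n(F)\ge1$, and a chain $f_0,\dots,f_L$ for $F^\oplus$ of space at most $s$, where $s\ge1$, with clause-sets $\Gamma_t$ over $\var(F^\oplus)$. Put
\[
\Lambda:=s\log(33ns)\ge5 .
\]
All assignments in segments are block assignments.

\subsection{Matchings and their weight}
\label{sec:match}

\begin{defi}
A \textbf{$t$-matching} is a set $M$ of literals from distinct blocks for which there is an injection $x\mapsto C_x$ from $M$ to $\Gamma_t$ with $x\in C_x$. Its \textbf{weight} is $(8s)^{\abs M}$.

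For a block assignment $\vp$ and $p<q$, let $U(\vp,p,q)$ be the set of all $M$ which use no block assigned by $\vp$ and are $t$-matchings for some $t$ with $p<t<q$. The total weight of this set is $W(\vp,p,q)$.
\end{defi}

A matching is counted once, however often it occurs. The set $U(\vp,p,q)$ is closed under taking subsets, and it can only shrink when $\vp$ is extended or the interval is shortened. We have $W(\vp,p,p+1)=0$, while for $q>p+1$ the empty matching gives $W(\vp,p,q)\ge1$. Since there are $4n$ literals,
\begin{equation}\label{eq:W}
W(\vp,p,q)\le\sum_{j=0}^s(4n\cdot8s)^j\le(33ns)^s=2^\Lambda .
\end{equation}

A \emph{completion} of $M$ is an assignment to exactly the blocks of $M$ which makes all of $M$ true. There are $2^{\abs M}$ completions.

\begin{examp}
For $\Gamma_t=\set{\set{u',v'},\set{u''}}$ the inclusion-maximal $t$-matchings are $\set{u'}$ and $\set{v',u''}$. A completion of $\set{u'}$ satisfies the first clause. It also decides the second, since it assigns the whole block of $u$.
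\end{examp}

\begin{lem}\label{lem:max}
Let $U:=U(\vp,p,q)$, and let $U^*$ be its set of inclusion-maximal members.
\begin{enumerate}
\item\label{max1} The weight of $U\setminus U^*$ is at most $W(\vp,p,q)/8$.
\item\label{max2} Let $M\in U^*$ be a $t$-matching with $p<t<q$, and let $\tau$ be a completion of $M$. Then $\vp\cup\tau$ makes $f_t$ constant.
\end{enumerate}
\end{lem}
\begin{proof}
Map each $M\in U\setminus U^*$ to some $M\cup\set x\in U$ with $x\notin M$. The image has $8s$ times the weight of $M$, and each member of $U$ has at most $s$ preimages. This gives Part \ref{max1}.

For Part \ref{max2}, the clauses $C_x$ with $x\in M$ are satisfied by $\tau$. Suppose that another clause of $\Gamma_t$ contains a literal $y$ not assigned by $\vp\cup\tau$. Then $M\cup\set y$ is a $t$-matching in $U$, contradicting maximality. So all clauses of $\Gamma_t$ are decided.
\end{proof}

Thus one maximal matching, at a cost of at most $2s$ in hardness, determines $f_t$ at \emph{all} times $t$ in the interval at which it occurs.

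\subsection{Shrinking a segment}
\label{sec:shrink}

We will complete a few maximal matchings, move $p$ to the last time at which one of them makes the chain true, and move $q$ to a later occurrence of one of them. That occurrence should come before half of the weight has appeared. We do not know the new $p$ in advance. However, it lies in a set of at most $2^{\Lambda+1}$ times which is independent of our choice of matchings, and so we can prepare for all cases at once.

\begin{lem}\label{lem:shrink}
For every segment $(\vp,p,q)$ with $q>p+1$ there is a segment $(\psi,p',q')$ with
\[
W(\psi,p',q')\le\tfrac78\,W(\vp,p,q)\quad\text{and}\quad\hd(\psi*F^\oplus)\ge\hd(\vp*F^\oplus)-8s\Lambda .
\]
\end{lem}
\begin{proof}
Let $U$ and $U^*$ be as in Lemma \ref{lem:max}, and let $W:=W(\vp,p,q)\ge1$.

\emph{The possible left ends.} For $M\in U^*$ and a completion $\tau$ of $M$, let $T(M,\tau)$ be the largest $t$ with $p<t<q$ such that $M$ is a $t$-matching and $\vp\cup\tau$ makes $f_t$ constant $1$. If there is no such $t$, let $T(M,\tau):=p$. Let $\mc T$ consist of $p$ and all these values. Then
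\[
\abs{\mc T}\le1+\sum_{M\in U^*}2^{\abs M}\le2W .
\]

For $t\in\mc T$ let $\hat t$ be the largest integer with $t<\hat t\le q$ and $W(\vp,t,\hat t)\le W/2$. It exists because $W(\vp,t,t+1)=0$. Call $t$ \emph{open} if $\hat t<q$. For open $t$ the set
\[
H(t):=U(\vp,t,\hat t+1)\sse U
\]
has weight greater than $W/2$. Each of its members is a $t'$-matching for some $t'$ with $t<t'\le\hat t$.

\emph{Choosing the matchings.} We choose $M_1,M_2,\ldots\in U^*$, no two of which share a block. When $M_1,\dots,M_j$ have been chosen, let $X_j$ be the set of members of $U$ sharing a block with one of them. Call an open $t$ \emph{hit} if $H(t)$ contains one of $M_1,\dots,M_j$. We stop as soon as
\begin{itemize}
\item[(a)] $X_j$ has weight at least $W/8$, or
\item[(b)] every open $t$ is hit.
\end{itemize}
Suppose that neither holds. By Lemma \ref{lem:max}, Part \ref{max1}, for each open $t$ the set $(H(t)\cap U^*)\setminus X_j$ has weight greater than $W/2-W/8-W/8=W/4$. Averaging over $U$ according to weight, we find $M_{j+1}\in U^*\setminus X_j$ which lies in $H(t)$ for at least a quarter of the open $t$ not yet hit.

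After $j$ choices at most $2W(3/4)^j$ open times are not hit. By \eqref{eq:W} we therefore stop with
\[
j\le\log_{4/3}(2W)+1\le2.41(\Lambda+1)+1\le4\Lambda .
\]
Apply Lemma \ref{lem:xor}, Part \ref{xor2}, to $M_1\cup\dots\cup M_j$. This yields $\psi$, with a loss in hardness of at most $2sj\le8s\Lambda$.

\emph{The new segment.} In case (a) we have $U(\psi,p,q)=U\setminus X_j$, and $(\psi,p,q)$ is as required.

In case (b) let $\tau_i$ be the completion of $M_i$ contained in $\psi$, and let
\[
p':=\max\set{p,\,T(M_1,\tau_1),\dots,T(M_j,\tau_j)}\in\mc T .
\]
Then $\psi$ makes $f_{p'}$ constant $1$. If $p'$ is not open, let $q':=q$. If $p'$ is open, then it is hit, so some $M_i$ is a $q'$-matching for some $q'$ with $p'<q'\le\widehat{p'}<q$. By Lemma \ref{lem:max}, Part \ref{max2}, the assignment $\vp\cup\tau_i$ makes $f_{q'}$ constant. As $q'>T(M_i,\tau_i)$, the constant is $0$.

Either way $(\psi,p',q')$ is a segment with $q'\le\widehat{p'}$. Its weight is at most $W(\vp,p',\widehat{p'})\le W/2$.
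\end{proof}

\begin{thm}\label{thm:main}
Let $F$ be an unsatisfiable clause-set with $n\ge1$ variables. If $F^\oplus$ has a chain of space at most $s$, where $s\ge1$, then
\[
\dep(F)\le\hd(F^\oplus)\le48\,s^3\log^2(33ns).
\]
\end{thm}
\begin{proof}
The first inequality is Lemma \ref{lem:xor}, Part \ref{xor3}. For the second, start with $(\emptyset,0,L)$ and apply Lemma \ref{lem:shrink} until $q=p+1$. The weight is at least $1$ before each application. So by \eqref{eq:W} there are at most $\Lambda/\log(8/7)+1\le6\Lambda$ applications. By Lemma \ref{lem:end} the final hardness is $0$, whence $\hd(F^\oplus)\le6\Lambda\cdot8s\Lambda$.
\end{proof}

\subsection{Monomial space and variable space}
\label{sec:cons}

\begin{thm}\label{thm:pcr}
The 6-CNFs $\Peb(G_n)^\oplus$ have $O(n)$ clauses and resolution refutations of length $O(n)$ and width at most $6$. For every field $\mathbb K$ we have
\[
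\msp_{\mathbb K}(\Peb(G_n)^\oplus)=\Omega(n^{1/3}/\log n),
\]
with a constant independent of $\mathbb K$.
\end{thm}
\begin{proof}
The upper bounds are standard \cite{BN08}. In topological order, derive for each vertex $v$ the two clauses expressing $v'\oplus v''=1$. This takes a bounded number of steps on at most six variables, and at the sink we obtain a contradiction.

Let $s$ be the monomial space; we may assume $s\le n$. Lemma \ref{lem:tochain}, Theorem \ref{thm:main} and Lemma \ref{lem:peb} give $s^3\log^2n=\Omega(n/\log n)$.
\end{proof}

These clause-sets have PCR refutations of linear size and constant degree over every field. So a single family separates monomial space from size and degree in all characteristics.

\begin{thm}\label{thm:vsp}
For every unsatisfiable $F$ with $\bot\notin F$, writing $n:=n(F)$ and $v:=\vsp(F)$, we have
\[
v\le\dep(F)\le384\,v^3\log^2(66nv).
\]
\end{thm}
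\begin{proof}
By Lemma \ref{lem:tochain}, Part \ref{tc2}, we can apply Theorem \ref{thm:main} with $s=2v$.
\end{proof}

Together with the upper bounds of Subsection \ref{sec:measures} and Lemma \ref{lem:xor} we obtain:

\begin{corol}\label{cor:all}
Each of the quantities $\dep(F)$, $\vsp(F)$, $\hd(F^\oplus)$, $\csp(F^\oplus)$ and $\msp_{\mathbb K}(F^\oplus)$ is bounded by a fixed polynomial in any other one and $\log(n(F)+2)$.
\end{corol}

\section{Clause space can be far below hardness}
\label{sec:upper}

We now show that the XOR-substitution cannot be omitted. In Subsection \ref{sec:nest} we construct chains of shallow decision trees for pebbling clause-sets. In Subsection \ref{sec:copies} we build clause-sets in which such a tree can be held in few clauses, and in Subsection \ref{sec:seps} we choose the parameters.

Fix integers $b\ge3$ and $h\ge2$, and a dag $G$ with vertex set $V$, where $\abs V\le b^{h-1}$. Let $P:=\Peb(G)$.

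\subsection{Nesting chains}
\label{sec:nest}

The reduction $\rk_{k+1}$ uses a literal $x$ after refuting $\ol x$. For chains the same rule costs one case distinction, however many literals are treated in this way.

\begin{lem}\label{lem:nest}
Let $X$ be a set of literals. Assume that $F\cup\set{\set x:x\in X}$ has a chain $(f_t)$, and that $F\cup\set{\set{\ol x}}$ has a chain $(g^x_j)$ for each $x\in X$. Then $F$ has a chain in which each member is some $f_t$ or some $(x\wedge f_t)\vee(\ol x\wedge g^x_j)$.
\end{lem}
\begin{proof}
Consider a step $f_t\wedge x\models f_{t+1}$ with $x\in X$. Between $f_t$ and $f_{t+1}$ insert the functions $(x\wedge f_{t+1})\vee(\ol x\wedge g^x_j)$ for $j=0,1,\dots$. The first is $\ol x\vee f_{t+1}$, which follows from $f_t$. The last is $x\wedge f_{t+1}$, which implies $f_{t+1}$. A step of $(g^x_j)$ using $A\in F$ becomes a step using $A$, and a step using $\set{\ol x}$ becomes a plain implication. Plain implications are legal steps, since $F$ is unsatisfiable and thus not empty.
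\end{proof}

\begin{defi}
A \textbf{window} is a non-empty set $S\sse V$ with $\abs S\le b$. In a \textbf{window tree} each inner node is labelled by a window $S$ and has one child for each assignment total on $S$. The leaves are labelled $0$ or $1$. Let $\mc D_j$ be the set of boolean functions on $V$ computed by window trees of height at most $j$.
\end{defi}

\begin{lem}\label{lem:trees}
$P$ has a chain all of whose members are in $\mc D_h$.
\end{lem}
\begin{proof}
Let $Z(v,d)$ be the set of vertices from which a path of exactly $d$ edges leads to $v$. Let $P(v,d)$ consist of all vertex clauses, the clause $\set{\ol v}$, and the clauses $\set u$ for $u\in Z(v,d)$. We show by induction on $j$ that every $P(v,b^j)$ has a chain in $\mc D_{j+1}$. This suffices, since $Z(z,b^{h-1})=\emptyset$ and so $P(z,b^{h-1})=P$.

Let $j=0$. If $v$ is a source, take the chain $1,\ \ol v,\ 0$. If $v$ has the predecessors $u,w$ (possibly equal), take $1,\ \ol v,\ \ol u\vee\ol w,\ \ol w,\ 0$.

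Assume the assertion for $j$, and put $d:=b^j$. Say that a function has \emph{type $c$} if there is a set $S$ of fewer than $c$ variables such that, for each $\sigma$ total on $S$, the function agrees on the extensions of $\sigma$ with a member of $\mc D_{j+1}$. We claim that every $P(v,cd)$ has a chain of functions of type $c$. For $c=1$ this is the assumption.

To pass from $c$ to $c+1$, apply Lemma \ref{lem:nest} with $F:=P(v,(c+1)d)$ and $X:=Z(v,d)$. The clause-set $F\cup\set{\set x:x\in X}$ contains $P(v,d)$, which has a chain in $\mc D_{j+1}$. For $x\in X$ we have $Z(x,cd)\sse Z(v,(c+1)d)$. So $F\cup\set{\set{\ol x}}$ contains $P(x,cd)$, which has a chain of type $c$. Adding $x$ to the respective set $S$ shows that the resulting functions have type $c+1$.

Functions of type $b$ are in $\mc D_{j+2}$, so the case $c=b$ completes the induction.
\end{proof}

\subsection{Holding a tree in few clauses}
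\label{sec:copies}

A tree becomes a single clause if there is a variable for each possible path. By Lemma \ref{lem:decide}, however, long clauses over such variables are cheap to decide, which would destroy the hardness. We therefore introduce these variables for several copies of each window, and allow one copy to be wrong.

\begin{defi}\label{def:E}
The set of \textbf{copies} is $I:=\set{0,\dots,h}^2$, divided into $h+1$ \textbf{rows} of $h+1$ copies each.
\begin{enumerate}
\item A \textbf{reading} of a window $S$ is a family $(\sigma^i_S)_{i\in I}$ of assignments total on $S$, all but at most one of which are equal. Their common value is the \textbf{majority}.
\item A \textbf{world} consists of an assignment $\pi$ total on $V$ and, for each window $S$, a reading with majority $\pi|_S$.
\item A \textbf{record} $\alpha$ is a set of at most $h$ pairs $(S,\sigma)$ with distinct windows $S$, where $\sigma$ is a partial assignment with $\var(\sigma)\sse S$.
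\item For each copy $i$ and record $\alpha$ there is a variable $e^i_\alpha$. It is true in a world iff $\sigma\sse\sigma^i_S$ for all $(S,\sigma)\in\alpha$. We write $e^i_{S,\sigma}$ if $\alpha=\set{(S,\sigma)}$. A clause over these variables is \textbf{valid} if it is true in every world.
\end{enumerate}
The clause-set $E=E(G,b,h)$ consists of all valid clauses of length at most $4$, together with the \textbf{$P$-clauses}
\[
\set{\neg e^i_{S,\vp_C},\ \neg e^j_{S,\vp_C}}\qquad(C\in P,\ S=\var(C),\ i,j\in I,\ i\ne j).
\]
\end{defi}

Here $\neg e$ denotes the complement of $e$. There are at most $(3\abs V)^b$ pairs $(S,\sigma)$, and so
\begin{equation}\label{eq:size}
n(E)\le(h+1)^2\bigl(1+(3\abs V)^b\bigr)^h=2^{O(h^2b\log b)} .
\end{equation}

\begin{lem}\label{lem:Espace}
$E$ is unsatisfiable, and $\csp(E)\le10h+8$.
\end{lem}
\begin{proof}
Take the chain $f_0,\dots,f_L$ of Lemma \ref{lem:trees}, with window trees $T_t$ of height at most $h$. We may assume that no path repeats a window, and that $T_0$ and $T_L$ are single leaves. Identify each leaf with the record of the windows and answers on its path. For a row $R$ let
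\[
C_t^R:=\set{e^i_\alpha: i\in R,\ \alpha\text{ a $1$-leaf of }T_t}.
\]
A \emph{$t$-memory} is a clause-set consisting of one subclause of $C^R_t$ for each row $R$. The valid unit clauses $\set{e^i_\emptyset}$ provide a $0$-memory, and the only $L$-memory is $\set\bot$. We claim that for every $t<L$, every $t$-memory $K$ and every $D=C^R_{t+1}$,
\begin{equation}\label{eq:step}
\rk_{8h+5}(\vp_D*(E\cup K))=\set\bot .
\end{equation}
By (H2) we can then derive a $(t+1)$-memory clause by clause, and afterwards delete the old clauses. This needs at most $(h+1)+h+(8h+7)=10h+8$ clauses at a time.

Assume that \eqref{eq:step} fails. By Lemma \ref{lem:decide} we can extend $\vp_D$ so as to decide $8h+4$ clauses, chosen adaptively, without unit-clause propagation on $E\cup K$ reaching a conflict. Call a literal \emph{true} once it has been set by the current assignment or by this propagation, and call its complement \emph{false}.

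\emph{Inspecting a window $S$.} For three distinct copies $i$, decide the clause $\set{e^i_{S,\sigma}:\sigma\text{ total on }S}$. It cannot be falsified. Otherwise propagation through the valid clauses
\[
\set{\neg e^i_{S,\sigma},\ e^i_{S,\sigma\cup\pao v0},\ e^i_{S,\sigma\cup\pao v1}}\qquad(v\in S\setminus\var(\sigma))
\]
would falsify the valid unit clause $\set{e^i_{S,\emptyset}}$. So for each of the three copies some $e^i_{S,\sigma}$ with $\sigma$ total on $S$ is true. Three different values of $\sigma$ would falsify a valid clause of length $3$. Hence $e^{i_1}_{S,\sigma}$ and $e^{i_2}_{S,\sigma}$ are true for some such $\sigma$ and some $i_1\ne i_2$. Call $\sigma$ the \emph{result} at $S$.

Now decide $\set{\neg e^i_{S,\sigma}:i\in I}$. If it is falsified, then all $e^i_{S,\sigma}$ are true. Otherwise some $e^j_{S,\sigma}$ is false, and we call $j$ the \emph{exception} at $S$. In this case the valid clauses
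\[
\set{\neg e^{i_1}_{S,\sigma},\ \neg e^{i_2}_{S,\sigma},\ e^j_{S,\sigma},\ e^i_{S,\sigma}}\qquad(i\notin\set{i_1,i_2,j})
\]
ensure that $e^i_{S,\sigma}$ is true for all $i\ne j$. The inspection has decided four clauses.

\emph{Reaching a conflict.} Take $A\in P$ with $f_t\wedge A\models f_{t+1}$. Walk down $T_t$, inspecting the windows and following the results, to a leaf $\beta$. In the same way reach a leaf $\beta'$ of $T_{t+1}$, and finally inspect $\var(A)$. A window met a second time is not inspected again. Altogether at most $4(2h+1)=8h+4$ clauses are decided.

The results agree on common variables. Indeed, for two incompatible results, two non-exceptional copies of each would falsify a valid clause of length $4$. So some $\pi$ total on $V$ extends all results, and one of three cases holds.
\begin{enumerate}
\item $\pi$ falsifies $A$. Then the result at $\var(A)$ is $\vp_A$, and a $P$-clause is falsified.
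\item $\beta$ is a $0$-leaf. Its at most $h$ windows have at most $h$ exceptions, so some row $R'$ contains none of them. For every $1$-leaf $\alpha$ of $T_t$ there are $(S,\sigma)\in\beta$ and $(S,\sigma')\in\alpha$ with $\sigma\ne\sigma'$. For $i\in R'$ the valid clause $\set{\neg e^i_{S,\sigma},\neg e^i_\alpha}$ then makes $e^i_\alpha$ false. Thus $C^{R'}_t$ is falsified, and with it a clause of $K$.
\item $\beta'$ is a $1$-leaf. Some $i\in R$ is not an exception at any window of $\beta'$, so $e^i_{S,\sigma}$ is true for all $(S,\sigma)\in\beta'$. The valid clauses $\set{e^i_\emptyset}$ and $\set{\neg e^i_\gamma,\neg e^i_{S,\sigma},e^i_{\gamma\cup\set{(S,\sigma)}}}$, for $\emptyset\ne\gamma\subset\beta'$ and $(S,\sigma)\in\beta'\setminus\gamma$, now show that $e^i_{\beta'}$ is true. But $\vp_D$ makes it false.
\end{enumerate}
Each case is a conflict, which proves \eqref{eq:step}.
\end{proof}

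\begin{lem}\label{lem:Ehard}
$\hd(E)\ge\dep(P)/(hb)$.
\end{lem}
\begin{proof}
A \emph{position} consists of a set $\mc S$ of windows, an assignment $\pi$ total on $\bigcup\mc S$, and for each $S\in\mc S$ a reading with majority $\pi|_S$. A position induces a partial assignment: $e^i_\alpha$ gets the value $\ve$ if its defining condition has the value $\ve$ for all choices of assignments $\sigma^i_S$ total on $S$, for the windows $S\notin\mc S$. Extending a position extends the induced assignment.

Let $\mc P_k$ be the set of assignments induced by positions with $\dep(\pi*P)>khb$. We check the conditions of Lemma \ref{lem:lb}.

Every position extends to a world, and this world agrees with the induced assignment. So no valid clause is falsified. Suppose that a $P$-clause for $C$ is falsified. As $C\ne\bot$, the window $\var(C)$ is then in $\mc S$, and two copies of its reading equal $\vp_C$. Hence the majority is $\vp_C$ and $\dep(\pi*P)=0$, which is excluded.

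Now let $e^i_\alpha$ be unassigned in a position with $\dep(\pi*P)>(k+1)hb$, and let $\ve\in\set{0,1}$. For the at most $h$ windows of $\alpha$ outside $\mc S$ we can choose $\sigma^i_S$ so that $e^i_\alpha$ gets the value $\ve$. By \eqref{eq:dep} we can extend $\pi$ to these windows while lowering the depth by at most $hb$. In each of them, let all copies other than $i$ agree with $\pi$. Since one copy may be wrong, this is a position. It induces an extension in $\mc P_k$ with $e^i_\alpha\to\ve$.

The empty position shows $\mc P_k\ne\emptyset$ for all $k<\dep(P)/(hb)$, and Lemma \ref{lem:lb} gives the assertion.
\end{proof}

\subsection{Separations and trade-offs}
\label{sec:seps}

\begin{thm}\label{thm:sep}
For all $b\ge3$ and $h\ge2$ there is an unsatisfiable 4-CNF $E_{b,h}$ with
\[
\log n(E_{b,h})=O(h^2b\log b),\qquad\csp(E_{b,h})\le10h+8,\qquad\hd(E_{b,h})=\Omega\Bigl(\frac{b^{h-2}}{h^2\log b}\Bigr),
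\]
where the constants are absolute. Every refutation of $E_{b,h}$ of length $L$ and clause space or monomial space $s$ satisfies $s\lceil\log L\rceil\ge\hd(E_{b,h})$.
\end{thm}
\begin{proof}
Let $E_{b,h}:=E(G_m,b,h)$ with $m=b^{h-1}$. The three bounds follow from \eqref{eq:size}, from Lemma \ref{lem:Espace}, and from Lemmas \ref{lem:Ehard} and \ref{lem:peb}. The last assertion follows from Lemmas \ref{lem:tochain} and \ref{lem:bisect}.
\end{proof}

Keeping the windows small gives an exponential gap between clause space and hardness.

\begin{corol}\label{cor:sep}
The 4-CNFs $E_{3,h}$ have $2^{O(h^2)}$ variables, clause space $O(h)$, and hardness $\Omega(3^h/h^2)$. Consequently:
\begin{enumerate}
\item Neither hardness nor the logarithm of tree-resolution size is bounded by a polynomial in $\csp(F)$ and $\log n(F)$. The same holds with $\msp_{\mathbb K}(F)$ in place of $\csp(F)$.
\item For large $h$, every refutation of $E_{3,h}$ of clause space or monomial space at most $2^{h/2}$ has length at least $2^{2^h}$.
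\end{enumerate}
\end{corol}
\begin{proof}
For the first part use (H3) and $\msp_{\mathbb K}=O(\csp)$. For the second note that $3/\sqrt2>2$.
\end{proof}

Keeping the height fixed gives constant space.

\begin{corol}\label{cor:const}
For every fixed $h\ge4$ there are 4-CNFs with arbitrarily many variables $N$, clause space at most $10h+8$, and hardness $\Omega((\log N)^{h-2}/(\log\log N)^{h-1})$.

In particular there is a family of 4-CNFs of clause space at most $48$, refutable in polynomial length, such that for every constant $s$ all refutations of clause space or monomial space at most $s$ have length
\[
N^{\Omega(\log N/(\log\log N)^3)} .
\]
\end{corol}
\begin{proof}
Let $b\to\infty$ in Theorem \ref{thm:sep}. Then $N\to\infty$ by (H3). From $\log N=O(b\log b)$ we get $b=\Omega(\log N/\log\log N)$, which gives the bound on hardness. The bound on length is the case $h=4$. By \cite{AD08}, a $k$-CNF of clause space $c$ has a refutation of width at most $c+k$, and constant width implies polynomial length.
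\end{proof}

\section{Conclusion and outlook}
\label{sec:conc}

After XOR-substitution, hardness determines clause space and monomial space up to a polynomial and logarithmic factors. This gave the lower bound for pebbling formulas in PCR, and the equivalence of variable space and depth. For general clause-sets, very long refutations can bring the clause space down to the logarithm of the hardness. We do not know whether either result is quantitatively optimal.

\subsection{The exponent}

The proof of Theorem \ref{thm:main} uses $O(s\log n)$ rounds, each with $O(s\log n)$ matchings of size at most $s$. The exponent $3$ in Theorem \ref{thm:vsp} cannot be lowered below $2$. Indeed, \cite{Ra18} gives clause-sets of variable space $v$, for $v$ up to $\sqrt n$, for which variable space $o(v^2)$ forces length $2^{2^{\Omega(v)}}$; these have depth $\Omega(v^2)$. We leave the correct exponent open. The monomial space of $\Peb(G_n)^\oplus$ also remains to be determined, our lower bound being well below the bound $\Omega(n/\log n)$ known for clause space.

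\subsection{The largest gap}

In terms of the number $N$ of variables, Corollary \ref{cor:sep} gives hardness $2^{\Omega(\sqrt{\log N})}$. Can clause-sets of polylogarithmic clause space have hardness $N^{\Omega(1)}$? For large constant clause space $s$, Corollary \ref{cor:const} gives hardness $(\log N)^{\Omega(s)}$. A matching upper bound $(\log N)^{O(s)}$ would place every clause-set of constant clause space at a polylogarithmic level of the hierarchy $\mc{UC}_k$, and so give it a tree-resolution refutation of quasi-polynomial size.

\end{document}
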